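\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\var}{\operatorname{var}}

\begin{document}

\title{On the Convergence and Efficiency of\\ Nonparametric Iterative Imputation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Iterative imputation, or chained equations, is often run with flexible regressions, but its convergence theory has been confined to parametric conditional models. We give a nonparametric theory for data missing at random, with arbitrary patterns and no assumption on the response probabilities beyond positivity. For categorical data, any regression methods with small deviance, compatible or not, bring the chain geometrically fast to a neighborhood of the maximum likelihood completion from every starting point. For continuous data with a positive H\"older density, we analyze piecewise polynomial regressions started on a coarse grid. After $O(\log n)$ sweeps the imputations attain the complete-data minimax rate in the supremum norm. If the smoothness exceeds the number of variables, one set of imputations serves for every regular estimating equation: Rubin's variance formula is asymptotically correct, and the combined estimator reaches the semiparametric efficiency bound as the number of imputations grows.
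\end{abstract}

\section{Introduction}

Iterative imputation fills in a data matrix one column at a time. A column is regressed on the others, using the cases in which it was observed, and its missing entries are redrawn from the fit. The procedure is standard in applied work \cite{Rag01,MICE}. Because it needs only a regression routine, it is frequently used with trees and other nonparametric methods \cite{BR10,NSJ}, in the hope that a flexible enough imputer will recover the distribution of the data and serve every later analysis.

The existing theory does not address that hope. Liu, Gelman, Hill, and Su \cite{LGHS} study parametric conditional models. They relate compatible models to joint Bayesian imputation, discuss consistency for incompatible models that contain the truth, and leave variance estimation open. Nonparametric regressions are generally incompatible, and at a finite sample size they do not contain the truth. Under missingness at random, one ideal regression step is known to be correct if all the other columns have already been imputed correctly \cite{NSJ}. This makes the truth a fixed point. It does not show that the iteration reaches it, and Example \ref{ExTrap} below exhibits a false fixed point.

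Three questions therefore arise. (1) Does nonparametric iterative imputation converge to the right distribution? (2) How much accuracy is lost relative to complete data? (3) Do Rubin's combining rules give valid inference? We answer them for arbitrary nonmonotone patterns, assuming about the mechanism only that it is missing at random and that the probability of a complete case is bounded below.

\begin{enumerate}
\item For categorical data, the chain converges geometrically from every start to a neighborhood of the maximum likelihood completion of the table. The regression methods are arbitrary and enter only through their deviances (Theorem \ref{ThmTable}).

\item For $p$ continuous variables with a density of smoothness $\beta>0$, iterative imputation with series regressions, begun on a coarse grid, attains the uniform error $(\log n/n)^{\beta/(2\beta+p)}$ after $O(\log n)$ sweeps, whatever the initial imputations. This is the minimax rate with complete data (Theorem \ref{ThmRate}).

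\item If $\beta>p$ and the regressions are undersmoothed, the combined estimator is asymptotically normal, Rubin's formula gives its variance, and that variance tends to the semiparametric bound as the number of imputations grows. The imputer does not model the response probabilities, which may be arbitrarily rough, and does not need to know the analysis (Theorem \ref{ThmEff}).
\end{enumerate}

This work draws on three literatures. The first concerns iterative imputation itself. Besides \cite{LGHS}, Hughes et al.\ \cite{Hughes} give conditions under which the algorithm is exactly a Gibbs sampler, which cover saturated multinomial models with suitable Dirichlet priors. Zhu and Raghunathan \cite{ZR} study parametric models when each case misses at most one variable. Kullback--Leibler arguments already appear in \cite{LGHS}. The idea of imputing so as to reduce the mutual information between the data and the pattern is developed by Yu et al.\ \cite{MIRI}, who regard chained equations as an approximation to their scheme. We use that functional, in the manner of alternating minimization \cite{CT}, and show that the saturated chained step minimizes it exactly.

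The second literature concerns nonparametric estimation under nonmonotone missingness at random. N\"af and Ch\'erief-Abdellatif \cite{NC} and Zou et al.\ \cite{Zou} recently obtained Hellinger rates, optimal up to logarithmic factors, for joint Bayesian and sieve likelihood estimators. They allow unbounded supports and unknown smoothness, which we do not. Their rate theorems do not cover chained equations or give limit distributions.

The third concerns inference. The efficiency bound is due to Robins, Rotnitzky, and Zhao \cite{RRZ}. It is defined through an operator equation that has no closed-form solution for general patterns. Van der Laan \cite{vdL} gives conditions for efficiency of a sieved nonparametric likelihood estimator, Sun and Tchetgen Tchetgen \cite{ST} use parametric response models, and \cite{Berrett,XTLR} contain recent constructions. Rubin's formula can fail when imputer and analyst use different models \cite{Meng,RW}, and nonparametric multiple imputation has been studied for a single incomplete variable \cite{Aerts}. To our knowledge, Theorems \ref{ThmRate} and \ref{ThmEff} are the first results on consistency, rates, and valid inference for a nonparametric chained-equations algorithm under general missingness at random.

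Section \ref{SecBack} fixes the notation. Section \ref{SecTable} treats categorical variables, and Section \ref{SecCont} treats continuous variables. Section \ref{SecEx} gives examples, and Section \ref{SecDisc} discusses the limits of the results. The longer proofs are in the appendices.

\section{Background}\label{SecBack}

There are $n$ independent copies of a pair $(X,R)$ with law $P$. Here $X=(X_1,\dots,X_p)$ has density $f$, and $R\in\{0,1\}^p$ has $R_j=1$ when $X_j$ is observed. We write $x_r$ for the coordinates of $x$ with $r_j=1$, and $x_{-j}$ for all coordinates but the $j$th. We see only $O=(R,X_R)$. Let $\pi_r(x)=P(R=r\mid X=x)$, let $\one$ be the complete pattern, and write $P\phi$ for the integral of a function $\phi(x,r)$.

\begin{itemize}
\item[A1] Each $\pi_r(x)$ depends on $x$ only through $x_r$, and $\pi_{\one}(x)\ge\kappa$ for some $\kappa\in(0,1)$.
\end{itemize}

Let $f_{-j}$ be the density of $X_{-j}$ and let $f_j=f/f_{-j}$. Under A1,
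\[
a_j(x)=P(R_j=1\mid X=x)=1-\sum_{r:r_j=0}\pi_r(x)
\]
is at least $\kappa$ and is free of $x_j$. Thus $f_j$ is the conditional density of $X_j$ given $X_{-j}$, both among cases with $R_j=1$ and within each pattern with $r_j=0$.

\subsection{Inference using multiple imputations}

The analyst's parameter is defined by a complete-data estimating function $\psi(x,\theta)\in\mathbb R^d$. No model of the analyst is assumed to hold.

\begin{itemize}
\item[A2] The parameter set $\Theta\subset\mathbb R^d$ is compact and convex. The function $\psi$ is measurable in $x$, and $\psi$ and its first two derivatives in $\theta$ are bounded. The only zero of $P\psi(\cdot,\theta)$ is an interior point $\theta_0$, and $J=P\partial_\theta\psi(\cdot,\theta_0)$ is nonsingular.
\end{itemize}

Put $\varphi=-J^{-1}\psi(\cdot,\theta_0)$ and $\Sigma=\var\varphi(X)$. On the $l$th of $m$ completed data sets, the analyst computes the value $\hat\theta^{(l)}$ that minimizes the norm of the sample mean of $\psi$, together with its sandwich variance estimate $U^{(l)}$. Rubin's rules \cite{Rubin87} are
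\[
\hat\theta_m=\frac1m\sum_l\hat\theta^{(l)},\qquad
\hat T_m=\frac1m\sum_lU^{(l)}+\frac{1+1/m}{m-1}\sum_l(\hat\theta^{(l)}-\hat\theta_m)(\hat\theta^{(l)}-\hat\theta_m)^\top .
\]

\subsection{The efficiency bound}

Let $E_O\phi=E(\phi\mid O)$, which averages out the missing coordinates under $f$. Call $\phi$ \emph{observed} if $\phi=E_O\phi$. The operator $\tau\mapsto E(E_O\tau\mid X)$ on $L^2(f)$ is self-adjoint and, by A1, bounded below by $\kappa$. So there is a unique $\tau$ for which
\begin{equation}\label{eif}
\varphi^*=E_O\tau\qquad\text{satisfies}\qquad E(\varphi^*\mid X)=\varphi .
\end{equation}
The function $\varphi^*$ is the efficient influence function for $\theta_0$ in the nonparametric model. That is, $\Sigma^*=\var\varphi^*$ is the smallest asymptotic variance of a regular estimator; see \cite{RRZ} and \cite[Section 25.5.3]{vdV}.

\subsection{Iterative imputation}

The chain starts from arbitrary imputations, which may depend on the observed data. Step $t$ concerns the variable $j=j_t$, where $j_t$ runs cyclically through $1,\dots,p$. It has two parts.
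\begin{enumerate}
\item[(a)] Compute a conditional density $g_t(x_j\mid x_{-j})$ from the current completed data, possibly using independent randomness.
\item[(b)] Redraw $X_{ij}$ from $g_t(\cdot\mid X_{i,-j})$, independently over the cases $i$ with $R_{ij}=0$.
\end{enumerate}
A \emph{sweep} consists of $p$ steps. We write $\PP_t$ for the empirical distribution of the completed pairs $(X_i,R_i)$ after step $t$.

\section{Categorical variables}\label{SecTable}

In this section $x$ ranges over a product of finite sets, with $K$ cells in all. We condition on the observed data and assume nothing about how they arose, except that every cell contains at least $\alpha n$ complete cases for some $\alpha>0$. Constants $C$ depend only on $p$.

\subsection{A descent property}

Let $Q^{obs}(x_r,r)$ be the observed proportions. A \emph{completion} is a probability table $Q(x,r)$ with these margins. Given $Q$, put
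\[
q(x)=\sum_rQ(x,r)\ge\alpha,\qquad \pi^Q_r(x)=Q(x,r)/q(x).
\]
We call $\pi^Q$ the \emph{apparent mechanism}. Margins and conditionals are indicated by their arguments, and terms with $Q^{obs}(x_r,r)=0$ are omitted from sums.

The log likelihood $\sum Q^{obs}(x_r,r)\log f(x_r)$ is strictly concave in $f$ and has a positive maximizer $\hat f$. Its score equations say that the numbers $\hat\pi_r(x)=Q^{obs}(x_r,r)/\hat f(x_r)$ sum to one over $r$. Hence $\hat Q=\hat f\hat\pi$ is a completion that is missing at random, as in \cite{GvR}, and $\hat\pi_{\one}\ge\alpha$. Define
\[
\Phi(Q)=\sum_{x,r}Q(x,r)\log\frac{\pi^Q_r(x)}{\hat\pi_r(x)}=\min_{q'}\KL(Q\,\|\,q'\hat\pi),
\]
where the minimum is over probability tables $q'(x)$ and is attained at $q$. Since $\sum Q\log\hat\pi$ is the same for all completions, $\Phi(Q)$ is the mutual information of $X$ and $R$ under $Q$ minus its value under $\hat Q$. In particular $0\le\Phi\le p\log2$.

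The \emph{saturated step} $F_j$ leaves the patterns with $r_j=1$ unchanged and sets
\[
F_jQ(x,r)=Q(x_{-j},r)\,Q(x_j\mid x_{-j},R_j=1)\qquad(r_j=0).
\]

\begin{lemma}\label{LemDescent}
When $r_j=0$, $\pi^{F_jQ}_r$ is free of $x_j$. Moreover,
\[
\Phi(Q)-\Phi(F_jQ)=\sum_xq(x)\KL\big(\pi^Q(x)\,\|\,\pi^{F_jQ}(x)\big).
\]
\end{lemma}

\begin{proof}
The $x$-margin of $F_jQ$ is $q(x_{-j})Q(x_j\mid x_{-j},R_j=1)$, so $\pi^{F_jQ}_r(x)=Q(x_{-j},r)/q(x_{-j})$ when $r_j=0$. On these patterns $\log(\pi^{F_jQ}/\hat\pi)$ is free of $x_j$, and $Q$ and $F_jQ$ have the same $x_{-j}$-margins. On the other patterns the two tables coincide. Hence $\Phi(F_jQ)=\sum Q\log(\pi^{F_jQ}/\hat\pi)$. Subtract this from $\Phi(Q)$.
\end{proof}

\subsection{Convergence of the chain}

The next lemma shows that the descent cannot stall away from $\hat Q$. Let
\[
d(Q,Q')=\max_x\Big\{\sum_r\Big(\sqrt{\pi_r^Q(x)}-\sqrt{\pi_r^{Q'}(x)}\Big)^2\Big\}^{1/2}.
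\]

\begin{lemma}\label{LemError}
Suppose that for each $j$ there is a completion $Q^j$ with $d(Q,F_jQ^j)\le\gamma$. Then $\Phi(Q)\le C\gamma^2/\alpha$.
\end{lemma}

Now let $Q_t$ be the completed table of the actual chain after step $t$, with arbitrary fits $g_t$. With $j=j_t$, define
\[
\dev_t=\sum_xQ_{t-1}(x,R_j=1)\log\frac{Q_{t-1}(x_j\mid x_{-j},R_j=1)}{g_t(x_j\mid x_{-j})} .
\]
Then $2n\dev_t$ is the usual residual deviance of the regression on its training cases.

\begin{theorem}\label{ThmTable}
Suppose that $E\dev_t\le\zeta$ for all $t$. Then, for all initial imputations and all $t$,
\[
E\|Q_t-\hat Q\|_1^2\le C\alpha^{-2}e^{-\alpha^2t/C}+C\alpha^{-5}(\zeta+K/n).
\]
\end{theorem}

Lemma \ref{LemError} and Theorem \ref{ThmTable} are proved in Appendix \ref{AppTable}.

\begin{remark}
The fits may come from trees, networks, or selected log-linear models, and the method may change between variables and between sweeps. Compatibility plays no part, and the deviances can be monitored during the run. If the chain is started from a stationary distribution, letting $t\to\infty$ removes the first term.
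\end{remark}

\begin{remark}\label{RemBB}
The Bayesian bootstrap \cite{Rubin81,RS} draws $g_t(\cdot\mid x_{-j})$ from the Dirichlet distribution whose parameters are the training counts $n_1,\dots,n_k$. Let $n_+$ be their sum, and suppose $\alpha n\ge2$. The reciprocal of the $i$th Dirichlet coordinate has mean $(n_+-1)/(n_i-1)$. Bounding $\KL$ by $\chi^2$, the expected divergence at this value of $x_{-j}$ is at most $\sum_i n_i/\{n_+(n_i-1)\}\le2k/n_+$. Thus we may take $\zeta=2K/n$.
\end{remark}

\section{Continuous variables}\label{SecCont}

We now let $X$ take values in $[0,1]^p$ and assume the following.

\begin{itemize}
\item[A3] $f\ge\kappa$, and $f$ is H\"older smooth of order $\beta>0$. That is, $f$ and its derivatives of order at most $k=\lceil\beta\rceil-1$ are bounded by $1/\kappa$, and those of order $k$ are H\"older continuous with exponent $\beta-k$ and constant $1/\kappa$.
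\end{itemize}

\subsection{The conditional models}

Let $1/h$ be an integer, and divide $[0,1]^p$ into $K=h^{-p}$ congruent cubes, called cells. Let $\cT$ be the space of functions that on each cell are polynomials of degree at most $s$ in each variable. At step $t$, draw independent standard exponential weights $\omega_{t1},\dots,\omega_{tn}$. The \emph{series fit} $g_t$ minimizes, over $g\in\cT$,
\begin{equation}\label{fit}
\sum_{i=1}^n\omega_{ti}R_{ij}\Big\{\frac12\int_0^1g(y,X_{i,-j})^2\,dy-g(X_i)\Big\},\qquad j=j_t .
\end{equation}
If the minimizer is not unique, or is not a conditional density, we use the uniform density instead.

This is the least squares conditional density estimator \cite{BCL} with Bayesian bootstrap weights. It is computed by linear regression of orthonormal basis functions of $X_j$ on basis functions of $X_{-j}$. For $s=0$ it draws a cell as in Remark \ref{RemBB} and then a uniform point in that cell. For $s\ge1$ the conditional models are incompatible (Example \ref{ExIncomp}). The algorithm has two stages.

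\begin{description}
\item[Stage 1.] From any initial imputations, run $\lceil\log n\rceil$ sweeps of series fits with degree $0$ and width $h_0=1/\lceil\log\log n\rceil$.
\item[Stage 2.] Continue with series fits of a fixed degree $s\ge\beta-1$ and width $h=h_n$. Number these steps $t=1,2,\dots$.
\end{description}
Throughout we assume $h\to0$ and $K\log n/n\to0$, and we put
\[
\varepsilon_n=h^\beta+(K\log n/n)^{1/2}.
\]
From here on, $C<\infty$ and $\lambda\in(0,1)$ denote constants that depend only on $p,s,\beta,\kappa$.

\subsection{Stability of the linearized chain}

We follow the effect of a step on averages of test functions $\phi(x,r)$. Let
\[
E_j\phi=\int\phi f_j\,dx_j,\qquad D_j=I-E_j,\qquad N=I-E_O,\qquad
b_j\phi=\frac1{a_j}\sum_{r:r_j=0}\pi_r\,\phi(\cdot,r).
\]
Let $\Pi_j$ be the orthogonal projection onto $\cT$ in $L^2(a_jf_{-j}\,dx)$, and define
\[
\Gamma_j\phi=r_j\phi+(1-r_j)E_j\phi,\qquad \Lambda_j\phi=r_jD_j\Pi_jb_j\phi,\qquad A_j=\Gamma_j+\Lambda_j .
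\]
The operator $\Gamma_j$ describes imputation from the true conditional density. The operator $\Lambda_j$ describes the feedback from estimating that density on imputed data. We shall show that $(\PP_t-P)\phi$ equals $(\PP_{t-1}-P)A_j\phi$, up to simulation noise, approximation error, and second-order terms.

The weight $a_jf_{-j}$ is free of $x_j$, and $\cT$ is a tensor product. So $\Pi_j$ maps functions free of $x_j$ to functions free of $x_j$. It follows that $\Lambda_j$ annihilates observed functions and that $A_j$ fixes them. The key fact is that products of the $A_j$ contract everything else, at a rate that does not deteriorate as the grid is refined. For $q=1,2$, let
\[
|\phi|_q=\Big(\frac1K\sum_{\text{cells }c}\ \sup_{x\in c,\ r}|\phi(x,r)|^q\Big)^{1/q}.
\]

\begin{proposition}\label{PropStab}
Assume A1 and A3. For all sufficiently small $h$, all $j_1,\dots,j_k$ that are consecutive in either cyclic order, and $q=1,2$,
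\[
|NA_{j_k}\cdots A_{j_1}\phi|_q\le C\lambda^k|\phi|_q .
\]
\end{proposition}

The proof is in Appendix \ref{AppStab}. It linearizes Lemma \ref{LemDescent}, which gives a mean-square bound, and then improves that bound by induction over subsets of the variables. The case $q=1$ is what gives uniform control of the fits in the next proposition, proved in Appendix \ref{AppLocal}.

\begin{proposition}\label{PropLocal}
Assume A1 and A3, and let $L=L_n\le n$ and $\delta=\delta_n$ satisfy $\lambda^L\le\delta\to0$. Consider a chain that uses arbitrary conditional densities at steps $-L<t\le0$ and series fits from step $1$ on. Suppose that, with probability tending to one, $\|g_t-f_{j_t}\|_\infty\le\delta$ for $-L<t\le0$. Put $\rho_t=\varepsilon_n+\delta\lambda^{\max(t,0)/2}$. Then, with probability tending to one,
\[
\|g_t-f_{j_t}\|_\infty\le C\rho_t,\qquad |(\PP_t-P)\phi|\le C\rho_t|\phi|_1,
\]
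for all $1\le t\le pn^2$ and all $\phi$ in any prescribed nonrandom family of at most $n$ bounded functions.
\end{proposition}

\subsection{Main theorems}

Let $\{B_\nu\}$ be the tensor Legendre basis of $\cT$. Each $B_\nu$ is supported on one cell and is scaled so that $\int B_\nu^2=1/K$. Then $\|B_\nu\|_\infty\le C$ and $|B_\nu|_1\le C/K$. The ordinary series density estimate from the completed data is $\tilde f_t=K\sum_\nu(\PP_tB_\nu)B_\nu$.

\begin{theorem}\label{ThmRate}
Assume A1 and A3. There is a constant $C_1$ such that, whatever the initial imputations, with probability tending to one,
\[
\|g_t-f_{j_t}\|_\infty+\|\tilde f_t-f\|_\infty\le C\varepsilon_n\qquad\text{for all }\ C_1\log n\le t\le pn^2 .
\]
The convergence is uniform over the laws satisfying A1 and A3.
\end{theorem}

\begin{remark}
For $h\asymp(\log n/n)^{1/(2\beta+p)}$ the bound is of order $(\log n/n)^{\beta/(2\beta+p)}$. This is the minimax rate for estimating $f$ in the supremum norm from complete data \cite{Stone}, so it cannot be improved.
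\end{remark}

\begin{proof}[Proof of Theorem \ref{ThmRate}]
Stage 1 has $t_0=p\lceil\log n\rceil$ steps and $K_0=h_0^{-p}$ cells. With probability tending to one, every coarse cell holds at least $\alpha n$ complete cases, where $\alpha=\kappa^2/(2K_0)$. The cell labels then form a chain to which Theorem \ref{ThmTable} applies with $\zeta=2K_0/n$.

Let $\hat g_j$ be the $j$th conditional of the piecewise constant density with cell probabilities $\hat f$. It depends only on the observed data. Because $\hat Q$ is missing at random, $h_0\hat g_j=\hat Q(x_j\mid x_{-j},R_j=1)$. At the $t$th step of Stage 1, Pinsker's inequality therefore gives
\[
h_0\|g_t-\hat g_{j_t}\|_\infty\le2\alpha^{-1}\|Q_{t-1}-\hat Q\|_1+(2\dev_t/\alpha)^{1/2}.
\]
Now $1/\alpha$ is of the order of a power of $\log\log n$. By Theorem \ref{ThmTable}, Markov's inequality, and a union bound, with probability tending to one and from any start,
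\begin{equation}\label{coarse}
\|g_t-\hat g_{j_t}\|_\infty\le h_0\quad\text{throughout the second half of Stage 1.}
\end{equation}

To compare $\hat g_j$ with $f_j$, consider an auxiliary chain on the same observed data. It makes $t_0$ steps with the true densities $f_j$ and then runs Stage 1. Apply Proposition \ref{PropLocal} to it, with width $h_0$, degree $0$, and smoothness $\min(\beta,1)$. Its fits are uniformly within $o(1)$ of the $f_j$, and they also satisfy \eqref{coarse}. Hence $\|\hat g_j-f_j\|_\infty\to0$ in probability.

By \eqref{coarse}, the actual chain therefore meets the hypothesis of Proposition \ref{PropLocal} at the start of Stage 2, with $L=\lfloor t_0/2\rfloor$ and a nonrandom $\delta\to0$. For $t\ge C_1\log n$ we have $\rho_t\le2\varepsilon_n$, which bounds $g_t-f_{j_t}$. Taking $\phi=B_\nu$ shows that $\tilde f_t$ is within $C\varepsilon_n$ of the projection of $f$ on $\cT$, and this projection is within $Ch^\beta$ of $f$. All the estimates depend on $P$ only through $p,\beta,\kappa$.
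\end{proof}

For inference, run $m\ge2$ chains with independent simulation. Stop each after a number of Stage 2 sweeps between $C_1\log n$ and $n^2$, with $C_1$ enlarged if necessary.

\begin{theorem}\label{ThmEff}
Assume A1--A3, and suppose that
\begin{equation}\label{under}
\sqrt n\,h^\beta\to0,\qquad K\log n/\sqrt n\to0 .
\end{equation}
Then, whatever the initial imputations, $nU^{(l)}\to\Sigma$ in probability and
\[
\big(\sqrt n(\hat\theta^{(l)}-\theta_0)\big)_{l=1}^m\ \Longrightarrow\ (Z_0+Z_l)_{l=1}^m ,
\]
where $Z_0\sim N(0,\Sigma^*)$ and $Z_1,\dots,Z_m\sim N(0,\Sigma^*-\Sigma)$ are independent. Consequently,
\[
\sqrt n(\hat\theta_m-\theta_0)\Longrightarrow N(0,\Sigma_m),\qquad \Sigma_m=\Sigma^*+(\Sigma^*-\Sigma)/m,
\]
and $n\hat T_m$ converges, jointly with it, to an independent random matrix with mean $\Sigma_m$. As $m\to\infty$, both $\Sigma_m$ and this matrix tend to the efficiency bound $\Sigma^*$.
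\end{theorem}

The proof is in Appendix \ref{AppEff}.

\begin{remark}
Condition \eqref{under} can be met whenever $\beta>p$, by taking $h\asymp n^{-a}$ with $1/(2\beta)<a<1/(2p)$. This choice involves neither $\pi$ nor $\psi$, so the same imputations serve all analysts. The limit is exactly the normal model from which Rubin's rules are derived. If $\Sigma^*$ is nonsingular, Wald regions based on $\hat T_m$ have nominal coverage as $n\to\infty$ and then $m\to\infty$.
\end{remark}

\begin{remark}
The proof explains the efficiency. Read backward in time, the chain applies $A_p,A_{p-1},\dots$ to the analyst's influence function $\varphi$. As $h\to0$, these become successive orthogonal projections of the error $\varphi^*-\phi$, and so the iteration solves \eqref{eif}. The simulation variance added at each step equals the decrease in squared error at that step. By Pythagoras' theorem, these variances sum to $\Sigma^*-\Sigma$, which is the between-imputation variance that Rubin's rules require.
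\end{remark}

\section{Examples}\label{SecEx}

\begin{example}[one incomplete variable]
Suppose that only $X_p$ can be missing. Then $b_p\varphi=(1-a_p)\varphi/a_p$, and with $\Pi_p$ replaced by its limit, the identity,
\[
A_p\varphi=E_p\varphi+\frac{r_p}{a_p}(\varphi-E_p\varphi).
\]
This is the augmented inverse probability weighted influence function. It is observed, so the iteration ends after one step. Theorem \ref{ThmEff} gives the between-imputation variance $E\{(a_p^{-1}-1)\var(\varphi\mid X_{-p})\}$.
\end{example}

\begin{example}[the series models are incompatible]\label{ExIncomp}
Let $p=2$ and $s\ge1$. The conditional density $g(x_1\mid x_2)=1+(x_1-\frac12)x_2$ lies in $\cT$. Suppose that a joint density has this conditional and has $x_2$-margin $w$ with mean $\mu$. Its other conditional is
\[
w(x_2)\,\frac{1+(x_1-\frac12)x_2}{1+(x_1-\frac12)\mu}.
\]
Where $w(x_2)>0$ and $x_2\ne\mu$, this is not a polynomial in $x_1$ on any interval. So the models are incompatible in the sense of \cite{LGHS}. They also need not contain the true conditionals.
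\end{example}

\begin{example}[a false fixed point]\label{ExTrap}
Let $X$ be uniform on $[0,1]^3$. Independently of $X$, let a case be complete with probability $1/2$, and otherwise reveal one coordinate chosen at random. Impute by copying the revealed value into the other two coordinates.

Now apply the saturated step to this population. The complete cases give no mass to $\{x_2=x_3\}$. On that set, the conditional law of $X_1$ among cases with $R_1=1$ is therefore the point mass at $x_2$, and the step changes nothing. The same holds for the other two steps. The imputed covariance of $X_1$ and $X_2$ stays at $1/24$, although the true value is $0$. Thus A1 and A3 do not ensure convergence from an arbitrary start when the regressions have unlimited resolution. This is the reason for Stage 1.
\end{example}

\section{Discussion}\label{SecDisc}

Chained equations need neither a joint model nor a correct parametric model in order to give valid and efficient inference under general missingness at random. In the proofs, the place of compatibility is taken by a descent property, which holds exactly for saturated regressions and approximately for series regressions on a common grid.

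Several questions remain. For continuous data we treat one family of regressions, and forests and networks are covered only for categorical data, through Theorem \ref{ThmTable}. The width $h$ is not chosen adaptively. We do not claim that $\beta>p$ is necessary in Theorem \ref{ThmEff}, and smoothness of $\pi$ and $\psi$ may allow a weaker condition. Tensor product regressions are impractical when $p$ is large, and our constants grow quickly with $p$.

\paragraph{The stationary distribution.}
Theorems \ref{ThmRate} and \ref{ThmEff} cover runs of up to $n^2$ sweeps. We do not describe the limit $t\to\infty$ of Stage 2 for fixed $n$. A stationary version is obtained by restarting. Before each sweep, with probability $1/n$, return to fixed initial imputations and begin Stage 1 again. This chain regenerates and has a unique stationary distribution, under which the time since the last restart is geometric with mean about $n$. That time lies in the permitted range with probability tending to one, so both theorems apply to draws from this stationary distribution.

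\appendix

\section{Proofs in Section \ref{SecTable}}\label{AppTable}

\begin{proof}[Proof of Lemma \ref{LemError}]
Call $\{x:x_r\text{ fixed}\}$ a fiber of the pattern $r$. By Lemma \ref{LemDescent}, changing one missing coordinate changes $\sqrt{\pi^Q_r}$ by at most $2\gamma$. Let $\tilde\pi_r(x)=Q^{obs}(x_r,r)/q(x_r)$, which is the $q$-average of $\pi_r^Q$ over the fiber. Then $|\sqrt{\pi_r^Q}-\sqrt{\tilde\pi_r}|\le2p\gamma$. Write
\[
\Phi(Q)=\sum Q\log(\pi^Q/\tilde\pi)+\sum Q^{obs}(x_r,r)\log\{\hat f(x_r)/q(x_r)\}.
\]
Using $\log y\le y-1$ and $\sum_{x,r}q\tilde\pi=1$, the first sum is at most
\[
\sum_{x,r}q\,\frac{(\pi^Q-\tilde\pi)^2}{\tilde\pi}\le4p^2\gamma^2\sum_{x,r}2q\Big(\frac{\pi^Q}{\tilde\pi}+1\Big)\le C\gamma^2 .
\]
The second sum is at most $\chi=\sum Q^{obs}(x_r,r)\hat f(x_r)/q(x_r)-1$, which we evaluate in two ways.

Put $w=\sum_r\tilde\pi_r-1=\sum_r(\tilde\pi_r-\pi_r^Q)$. Then $|w|\le C\gamma$ and $\sum_xqw=0$, so
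\[
\chi=\sum_x\hat fw=\sum_x(\hat f-q)w\le C\gamma\|\hat f-q\|_1 .
\]
On the other hand, $Q^{obs}(x_r,r)=\hat\pi_r\hat f(x_r)$, and $\sum_{r,x_r}\hat\pi_r\hat f(x_r)=\sum_{r,x_r}\hat\pi_rq(x_r)=1$. Hence
\[
\chi=\sum_{r,x_r}\hat\pi_r\frac{\{\hat f(x_r)-q(x_r)\}^2}{q(x_r)}\ge\alpha\sum_x\frac{(\hat f-q)^2}{q}\ge\alpha\|\hat f-q\|_1^2 .
\]
The two displays give $\chi\le C\gamma^2/\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmTable}]
Put $\epsilon=\zeta+K/n$, $j=j_t$, and $Q_t'=F_jQ_{t-1}$. Let $Q_t''$ be the conditional mean of $Q_t$ given $g_t$ and the past. Each count $nQ_t(x,r)$ is conditionally binomial or constant. Bounding $\KL$ by $\chi^2$ gives
\begin{equation}\label{samp}
E\KL(Q_t\,\|\,Q_t'')\le2^pK/n .
\end{equation}

Let $q'(x)=q_{t-1}(x_{-j})g_t(x_j\mid x_{-j})$. On patterns with $r_j=0$, the ratio $Q_t''/q'$ equals $\pi^{Q_t'}$. On the other patterns it equals $\pi^{Q_t'}$ times $Q_{t-1}(x_j\mid x_{-j},R_j=1)/g_t$. Therefore $\KL(Q_t''\|q'\hat\pi)=\Phi(Q_t')+\dev_t$. Since $\Phi(Q_t)\le\KL(Q_t\|q'\hat\pi)$, and $\log(Q_t''/q'\hat\pi)$ is known before the draw,
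\[
E\Phi(Q_t)\le E\KL(Q_t\|Q_t'')+E\KL(Q_t''\|q'\hat\pi)\le E\Phi(Q_t')+C\epsilon .
\]
Let $d_H^2(Q,Q')=\sum(\sqrt Q-\sqrt{Q'})^2$, which is at most $\KL(Q\|Q')$. By this inequality and Lemma \ref{LemDescent},
\begin{equation}\label{onestep}
E\Phi(Q_t)\le E\Phi(Q_{t-1})-\alpha E\,d(Q_{t-1},Q_t')^2+C\epsilon .
\end{equation}

For vectors $y,z$ we have $\big|y/|y|-z/|z|\big|\le2|y-z|/|y|$, and so $d\le2\alpha^{-1/2}d_H$. Also $d_H^2(Q_t',Q_t'')\le\dev_t/\alpha$, because $Q_{t-1}(x_{-j},R_j=1)\ge\alpha$. With \eqref{samp}, these give $E\,d(Q_t',Q_t)^2\le C\epsilon/\alpha^2$.

Apply Lemma \ref{LemError} to $Q_0$, with $\gamma=\sum_{t=1}^p\{d(Q_{t-1},Q_t')+d(Q_t',Q_t)\}$. This yields
\[
E\Phi(Q_0)\le\frac C\alpha\sum_{t=1}^pE\,d(Q_{t-1},Q_t')^2+\frac{C\epsilon}{\alpha^3}.
\]
Summing \eqref{onestep} over the sweep, we obtain $E\Phi(Q_p)\le(1-\alpha^2/C)E\Phi(Q_0)+C\epsilon/\alpha$. The same holds for every sweep. Using \eqref{onestep} for the remaining steps,
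\[
E\Phi(Q_t)\le Ce^{-\alpha^2t/C}+C\epsilon/\alpha^3 .
\]
Finally, $\|Q-q\hat\pi\|_1\le\sqrt{2\Phi(Q)}$ by Pinsker's inequality. The complete pattern contributes at least $\alpha\|q-\hat f\|_1$ to this norm. Hence $\|Q-\hat Q\|_1\le(1+1/\alpha)\sqrt{2\Phi(Q)}$, and the theorem follows.
\end{proof}

\section{Proof of Proposition \ref{PropStab}}\label{AppStab}

We use a second family of norms, which ignores points where $\pi_r(x)=0$. Let
\[
\|\phi\|_c^2=K\int_c\sum_r\pi_r\phi^2\,dx,\qquad \|\phi\|_{(q)}=\Big(\frac1K\sum_c\|\phi\|_c^q\Big)^{1/q}\le|\phi|_q,\qquad\|\phi\|_{(\infty)}=\max_c\|\phi\|_c .
\]
Three elementary facts are used here and in the later appendices.

\begin{enumerate}
\item[(F1)] If $|\gamma|\le1$, then $\phi\mapsto\int\phi\gamma\,dx_j$ has norm at most one for $|\cdot|_q$, and $\phi\mapsto(1-r_j)\int\phi\gamma\,dx_j$ has norm at most one for $\|\cdot\|_{(q)}$. Indeed, the size of the image on a cell is at most the average size of $\phi$ over the line of cells through it in direction $j$. The second assertion uses that $\pi_r$ is free of $x_j$ when $r_j=0$. In particular $\Gamma_j$, $E_O$, and $N$ are bounded in all these norms.

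\item[(F2)] The projection $\Pi_j$ acts cell by cell, with a weight between $\kappa^2$ and $1/\kappa$. Norms on polynomials of fixed degree are equivalent, so $\sup_c|\Pi_jv|^2\le CK\int_cv^2$. Hence $|\Lambda_j\phi|_q\le C\|\phi\|_{(q)}$ and $\|\Lambda_j\phi\|_\infty\le C\|\phi\|_\infty$.

\item[(F3)] Fix $r$ and $x_r$. On the missing coordinates, a product of $p$ consecutive $\Gamma_j$ is a Markov kernel that preserves $f(\cdot\mid x_r)$ and has density between $\kappa^{2p}$ and $\kappa^{-2p}$. By Doeblin's argument, for $k\ge p$, the function $|N\Gamma_{j_k}\cdots\Gamma_{j_1}\phi|$ is at most $C\lambda^k$ times the integral of $|\phi|$ over the missing coordinates. With (F1), this gives $|N\Gamma_{j_k}\cdots\Gamma_{j_1}\phi|_q\le C\lambda^k|\phi|_q$ for all $k$. Also, $N$ commutes with each $\Gamma_j$.
\end{enumerate}
We enlarge $\lambda<1$ a bounded number of times to absorb polynomial factors in $k$.

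\paragraph{Step 1: freezing the density.}
Let $\bar f$ be the cellwise average of $f$. A bar on an operator means that it is formed with $\bar f$ in place of $f$, keeping $\pi$. Facts (F1)--(F3) continue to hold. In Steps 1--3, inner products are taken under $\bar P=\bar f\pi$.

Because $\bar f$ is constant on cells, $\bar\Pi_j$ is also the orthogonal projection onto $\cT$ in $L^2(a_j\bar f\,dx)$. In that space $\bar E_j$ is self-adjoint and maps $\cT$ into $\cT$, so it commutes with $\bar\Pi_j$. Put $b_j^*u=a_j^{-1}\sum_{r:r_j=1}\pi_ru(\cdot,r)$. Then
\[
\langle\bar\Lambda_j\phi,u\rangle=\int a_j\bar f\,(\bar D_j\bar\Pi_jb_j\phi)\,b_j^*u\,dx=\langle\phi,(1-r_j)\bar D_j\bar\Pi_jb_j^*u\rangle .
\]
So the adjoint of $\bar A_j$ is
\[
G_ju=r_ju+(1-r_j)(\bar E_ju+\bar D_j\bar\Pi_jb_j^*u),
\]
and it preserves $\cN=\{u:\bar E_Ou=0\}$.

\paragraph{Step 2: contraction on slabs.}
For $S\subset\{1,\dots,p\}$, an \emph{$S$-slab} is the set obtained by confining each $x_j$, $j\in S$, to one grid interval. Define
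\[
\|u\|_S^2=\max_{S\text{-slabs}}\ h^{-|S|}\int_{\rm slab}\sum_r\pi_ru^2\bar f\,dx .
\]
These norms increase with $S$. Let $\cN_S\supset\cN$ consist of those $u$ for which $\bar E_Ou$ vanishes on every pattern that observes all of $S$. Put
\[
G_j^S=G_j\quad(j\notin S),\qquad G_j^Su=r_ju+(1-r_j)\bar\Pi_jb_j^*u\quad(j\in S).
\]
These operators preserve $\cN_S$ and act on each slab separately. We claim that
\begin{equation}\label{slab}
\|G^S_{j_k}\cdots G^S_{j_1}u\|_S\le C\lambda^k\|u\|_S\qquad(u\in\cN_S).
\end{equation}

Fix a slab, let $\|\cdot\|$ be the $L^2(\bar P)$ norm on it, and put $V(u)=\min_{\tau\in\cT}\|u-\tau\|^2$. Every $u\in\cN_S$ vanishes on the complete pattern. By the Cauchy--Schwarz inequality, $(\sum_r\pi_ru)^2\le(1-\kappa)\sum_r\pi_ru^2$. So the projection of $u$ onto functions of $x$ has squared norm at most $(1-\kappa)\|u\|^2$, and
\[
\kappa\|u\|^2\le V(u)\le\|u\|^2 .
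\]
Thus $V$ defines an equivalent inner product on $\cN_S$. Let $\cU_j\subset\cN_S$ be the closed subspace of functions of the form $(1-r_j)v$ if $j\in S$, and of the form $(1-r_j)\bar D_jv$ if $j\notin S$.

We check that $G_j^Su$ minimizes $V$ over $u+\cU_j$. For $j\in S$, the best $\tau$ for the patterns with $r_j=1$ is $\bar\Pi_jb_j^*u$, and the other patterns can be set equal to it. For $j\notin S$ and $u'\in u+\cU_j$,
\begin{align*}
\|u'-\tau\|^2={}&\|r_j(u-b_j^*u)\|^2+\|r_j\bar E_j(b_j^*u-\tau)\|^2+\|(1-r_j)\bar E_j(u-\tau)\|^2\\
&+\|r_j\bar D_j(b_j^*u-\tau)\|^2+\|(1-r_j)\bar D_j(u'-\tau)\|^2 .
\end{align*}
Since $\bar E_j\cT\subset\cT$, the components $\bar E_j\tau$ and $\bar D_j\tau$ can be chosen independently. The fourth term is minimized by $\bar D_j\tau=\bar D_j\bar\Pi_jb_j^*u$, and the fifth then vanishes at $u'=G_ju$. In both cases, therefore, $G_j^S$ is the $V$-orthogonal projection onto the complement of $\cU_j$.

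Next, every $u\in\cN_S$ can be written as $\sum_jv_j$, with $v_j\in\cU_j$ and $\sum_j\|v_j\|\le C\|u\|$. A pattern that misses some $j\in S$ is assigned wholly to one such $v_j$. On the remaining patterns $\bar E_Ou=0$, and we telescope:
\[
u=\sum_{k\ge1}(I-\bar\Gamma_{j_k})\bar\Gamma_{j_{k-1}}\cdots\bar\Gamma_{j_1}u .
\]
The $k$th term lies in $\cU_{j_k}$, and by (F3) its norm is at most $C\lambda^k\|u\|$.

We finish with the standard argument for subspace corrections \cite{Xu}. Let $u=u^0,u^1,\dots,u^p$ be the iterates over a sweep, and put
\[
\Omega=V(u)-V(u^p)=\sum_iV(u^i-u^{i-1}).
\]
Each $v_j$ is $V$-orthogonal to the iterate produced by $G_j^S$, and that iterate is within $V$-distance $\sqrt{p\Omega}$ of $u$. Hence
\[
V(u)=\sum_jV(u,v_j)\le\sqrt{p\Omega}\sum_j\|v_j\|\le C\sqrt{\Omega V(u)} .
\]
So $V(u^p)\le(1-1/C)V(u)$, which proves \eqref{slab}.

\paragraph{Step 3: induction over $S$.}
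Let $u_k=G_{j_k}\cdots G_{j_1}u$ with $u\in\cN$. We show that $\|u_k\|_S\le C\lambda^k\|u\|_S$ for every $S$. For $S=\emptyset$ this is \eqref{slab}. For $j\in S$ and any $v$,
\[
(G_j-G_j^S)v=(1-r_j)\bar E_j(v-\bar\Pi_jb_j^*v)\in\cN_S .
\]
This function is free of $x_j$, and so are the weights $\pi_r$ on the patterns where it is nonzero. Its $S$-norm is therefore at most $C$ times its $(S\setminus\{j\})$-norm, which is at most $C\|v\|_{S\setminus\{j\}}$. By the induction hypothesis,
\[
u_k=G^S_{j_k}u_{k-1}+w_k,\qquad w_k\in\cN_S,\qquad\|w_k\|_S\le C\lambda^k\|u\|_S .
\]
Now \eqref{slab} gives $\|u_k\|_S\le C(k+1)\lambda^k\|u\|_S$, and we enlarge $\lambda$.

The cases $S=\emptyset$ and $S=\{1,\dots,p\}$ give geometric decay in $\|\cdot\|_{(2)}$ and $\|\cdot\|_{(\infty)}$. The adjoint of $\bar N\bar A_j\bar N$ is $G_j\bar N$. By duality, products of $k$ consecutive operators $\bar N\bar A_j\bar N$ have norm at most $C\lambda^k$ in $\|\cdot\|_{(2)}$ and in $\|\cdot\|_{(1)}$.

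\paragraph{Step 4: returning to $f$.}
By A3, $\|f-\bar f\|_\infty\le Ch^{\min(\beta,1)}$. The integration kernels in $E_j$ and $E_O$, and the weight in $\Pi_j$, differ from their barred versions by the same order. By (F1) and (F2), $NA_jN-\bar N\bar A_j\bar N$ has norm $O(h^{\min(\beta,1)})$ in $\|\cdot\|_{(q)}$.

Choose $k_0$ so that the barred products of length $k_0$ have norm at most $1/4$. For small $h$, the unbarred products then have norm at most $1/2$. Since $NA_j=NA_jN$, the iterates $\phi_k=A_{j_k}\cdots A_{j_1}\phi$ satisfy $\|N\phi_k\|_{(q)}\le C\lambda^k\|\phi\|_{(q)}$. Finally, since $\Lambda_j=\Lambda_jN$,
\[
\phi_k=\Gamma_{j_k}\cdots\Gamma_{j_1}\phi+\sum_{i=1}^k\Gamma_{j_k}\cdots\Gamma_{j_{i+1}}\Lambda_{j_i}N\phi_{i-1}.
\]
Apply $N$ and use (F2) and (F3) to obtain $|N\phi_k|_q\le C(k+1)\lambda^k|\phi|_q$. Enlarging $\lambda$ completes the proof. \qed

\section{Proof of Proposition \ref{PropLocal}}\label{AppLocal}

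Write $j=j_t$, $\Delta_t=\PP_t-P$, and $e_t=g_t-f_j$. The two sources of simulation noise are
\[
M_t\phi=\PP_t\phi-\PP_{t-1}\Big\{r_j\phi+(1-r_j)\int\phi g_t\,dx_j\Big\},\qquad
W_t\phi=\frac1n\sum_i(\omega_{ti}-1)\phi(X_i,R_i),
\]
where $X_i$ is the completed case before step $t$. Put $\PP^\omega_{t-1}=\PP_{t-1}+W_t$. Since $P\Gamma_j=P$,
\begin{equation}\label{exact}
\Delta_t\phi=\Delta_{t-1}\Gamma_j\phi+\PP_{t-1}\Big\{(1-r_j)\int\phi e_t\,dx_j\Big\}+M_t\phi .
\end{equation}
If $\phi$ is observed, then $M_t\phi=0$ and $\Delta_t\phi$ does not depend on $t$.

Let $H\ge1$ be a constant to be chosen, and take $n$ so large that $H^2\rho_0\le1$. Constants $C$ will not depend on $H$. Let $\cE_t$ be the event that $\|e_v\|_\infty\le\delta$ for $-L<v\le0$ and that, for $1\le v\le t$, the fit $g_v$ minimizes \eqref{fit} and satisfies $\|e_v\|_\infty\le H\rho_v$. On $\cE_t$, all these fits are bounded by $C$.

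A bound is said to hold \emph{on $\cE_t$} if the probability that $\cE_t$ occurs and the bound fails is $O(n^{-B})$, where $B$ can be made as large as we like by enlarging $C$. We apply such bounds only to nonrandom test functions. Their number is at most a fixed power of $n$, so a union bound covers them all.

\begin{lemma}\label{LemCrude}
On $\cE_t$, the following hold for $0\le v\le t$ and nonrandom $\phi$.
\begin{enumerate}
\item[(i)] Every cell has mass at most $C/K$ under $\PP_v$ and $\PP_v^\omega$. Hence both measures integrate every function $\chi$, random or not, to at most $C|\chi|_1$ in absolute value.
\item[(ii)] $|M_v\phi|+|W_{v+1}\phi|+|\Delta_vE_O\phi|\le C\varepsilon_n|\phi|_1$.
\item[(iii)] $|\Delta_v\phi|\le CH\rho_v|\phi|_1$, and $|\Delta_0\phi|\le C\rho_0|\phi|_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a pattern $r$, a cell $c$, and a time $v\ge-L+p$. Let $n_0$ count the cases with pattern $r$ whose observed coordinates lie in the corresponding sides of $c$. Let $n_i$ count those among them for which the first $i$ coordinates redrawn during the $p$ steps ending at $v$ also do so. The count $n_0$ is binomial, with mean at most $Cnh^{|r|}$. Given the past and a bounded fit, $n_i$ is dominated by a binomial variable with parameters $n_{i-1}$ and $Ch$. Since $nh^p\ge\log n$, Chernoff's inequality gives successively $n_i\le Cnh^{|r|+i}$. This proves (i) for $\PP_v$, for all $v\ge-L+p$.

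Given the past and the fit, $nM_v\phi$ is a sum of independent centered terms. Each is bounded by $2\|\phi\|_\infty\le2K|\phi|_1$. By (i) and (F1), the total variance is at most $Cn|\phi|_2^2\le CnK|\phi|_1^2$. Bernstein's inequality gives the bound on $M_v\phi$, for all $v>-L+p$. The same argument applies to the observed data, and, with the subexponential form of the inequality, to $W_{v+1}\phi$. This proves (ii). Taking $\phi$ to be the indicator of a cell completes (i).

For (iii), apply \eqref{exact} to $N\phi$ and iterate back to time $-L+p$. By (i), (ii), (F1), and (F3),
\[
|\Delta_vN\phi|\le C|\phi|_1\Big\{\lambda^{v+L}+\sum_{-L+p<v'\le v}\lambda^{v-v'}(\|e_{v'}\|_\infty+\varepsilon_n)\Big\}.
\]
Now use $\lambda^L\le\delta$ and $\rho_{v'}\le\lambda^{-(v-v')/2}\rho_v$.
\end{proof}

\paragraph{Step 1: the normal equations.}
Work on $\cE_{t-1}$, with $t\ge1$. By A3 and Taylor's theorem, there is $g_j^*\in\cT$ with $\|g_j^*-f_j\|_\infty\le Ch^\beta$. The matrix with entries
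\[
K\,\PP^\omega_{t-1}\Big(r_j\int B_\nu B_{\nu'}\,dx_j\Big)
\]
is block diagonal, with one block of bounded size for each cell. Its population version has entries $K\int B_\nu B_{\nu'}a_jf_{-j}\,dx$ and is at least $\kappa^2I$. By Lemma \ref{LemCrude}, the entries differ by at most $CH\rho_0=o(1)$. So \eqref{fit} has a unique minimizer $g$.

The normal equations say that $\PP^\omega_{t-1}\{r_j(\int\tau g\,dx_j-\tau)\}=0$ for all $\tau\in\cT$. Taking $\tau=\int g\,dx_j-1$ gives $\PP^\omega_{t-1}(r_j\tau^2)=0$, so $\int g\,dx_j=1$. With $d_t=g-g_j^*$, the normal equations and Lemma \ref{LemCrude}(i) give
\begin{equation}\label{normal}
\PP^\omega_{t-1}\Big(r_j\int\tau d_t\,dx_j\Big)=\PP^\omega_{t-1}(r_jD_j\tau)+O(h^\beta|\tau|_1)\qquad(\tau\in\cT).
\end{equation}
Take $\tau=B_\nu$ and invert the blocks. Since $P(r_jD_j\tau)=0$ and $|r_jD_jB_\nu|_1\le C/K$, we obtain
\begin{equation}\label{fitbound}
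\|g-f_j\|_\infty\le C\varepsilon_n+CK\max_\nu|\Delta_{t-1}(r_jD_jB_\nu)| .
\end{equation}
By Lemma \ref{LemCrude}(iii), the right side is $o(1)$. Hence $g>0$, and $g_t=g$.

\paragraph{Step 2: expansion of one step.}
Work on $\cE_t$. Fix a nonrandom $\phi$ and put $\tau=\Pi_jb_j\phi$, so that $|\tau|_1\le C|\phi|_1$. Define
\[
\chi_\nu=(1-r_j)\int\phi B_\nu\,dx_j,\qquad \chi_\nu'=r_j\int\tau B_\nu\,dx_j .
\]
These functions are nonrandom. By the definitions of $b_j$ and $\Pi_j$,
\[
P\chi_\nu=\int a_jf_{-j}(b_j\phi)B_\nu\,dx=\int a_jf_{-j}\,\tau B_\nu\,dx=P\chi_\nu' .
\]
Each $B_\nu$ is supported on a single cell, so (F1) gives $\sum_\nu(|\chi_\nu|_1+|\chi_\nu'|_1)\le C|\phi|_1$. By Lemma \ref{LemCrude},
\[
\sum_\nu|\PP_{t-1}\chi_\nu-\PP^\omega_{t-1}\chi_\nu'|\le CH\rho_t|\phi|_1 .
\]
The coefficients of $d_t$ in the basis are at most $C\|d_t\|_\infty\le CH\rho_t$, and $e_t=d_t+O(h^\beta)$. Therefore
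\[
\PP_{t-1}\Big\{(1-r_j)\int\phi e_t\,dx_j\Big\}=\PP^\omega_{t-1}\Big(r_j\int\tau d_t\,dx_j\Big)+O\{(h^\beta+H^2\rho_t^2)|\phi|_1\}.
\]
Combine this with \eqref{exact} and \eqref{normal}, noting that $r_jD_j\tau=\Lambda_j\phi$ has mean zero under $P$. We obtain
\begin{equation}\label{one}
\Delta_t\phi=\Delta_{t-1}A_j\phi+M_t\phi+W_t\Lambda_j\phi+O\{(h^\beta+H^2\rho_t^2)|N\phi|_1\}.
\end{equation}
We may write $|N\phi|_1$ in place of $|\phi|_1$ because the remainder is linear in $\phi$ and vanishes on observed functions.

\paragraph{Step 3: iteration.}
Put $\phi_0=\phi$, and for $0\le k<t$ let
\[
\phi_{k+1}=A_{j_{t-k}}\phi_k,\qquad \xi_k=M_{t-k}\phi_k+W_{t-k}\Lambda_{j_{t-k}}\phi_k .
\]
By Proposition \ref{PropStab}, $|N\phi_k|_1\le C\lambda^k|\phi|_1$. Since $\phi_{k+1}-\phi_k=(A_{j_{t-k}}-I)N\phi_k$, we also have $|\phi_k|_1\le C|\phi|_1$. Iterate \eqref{one}, and bound $\Delta_0N\phi_t$ by Lemma \ref{LemCrude}(iii). As $\sum_{k<t}\lambda^k\rho_{t-k}^2\le C(\varepsilon_n^2+\delta^2t\lambda^t)$, we get, on $\cE_t$,
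\begin{equation}\label{master}
\Delta_t\phi=\Delta_0E_O\phi_t+\sum_{k=0}^{t-1}\xi_k+O\big[\{h^\beta+\rho_0\lambda^t+H^2(\varepsilon_n^2+\delta^2t\lambda^t)\}|\phi|_1\big].
\end{equation}
By Lemma \ref{LemCrude}(ii), the first term is at most $C\varepsilon_n|\phi|_1$, and $|\xi_k|\le C\varepsilon_n\lambda^k|\phi|_1$. Also $\varepsilon_n^2+\delta^2t\lambda^t\le C\rho_0\rho_t$ and $H^2\rho_0\le1$. Hence
\[
|\Delta_t\phi|\le C\rho_t|\phi|_1\qquad\text{on }\cE_t,
\]
with $C$ independent of $H$. For $t=0$ this bound is part of Lemma \ref{LemCrude}(iii).

Insert the bound into \eqref{fitbound} at step $t+1$. On $\cE_t$ we obtain $\|e_{t+1}\|_\infty\le C_0\rho_{t+1}$, with $C_0\ge1$ independent of $H$. Choose $H=C_0$. Then $\cE_t\setminus\cE_{t+1}$ has probability smaller than any required power of $1/n$. Summing over $t\le pn^2$ proves the proposition. \qed

\section{Proof of Theorem \ref{ThmEff}}\label{AppEff}

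The proof of Theorem \ref{ThmRate} shows that Proposition \ref{PropLocal}, and with it \eqref{master}, applies to each chain. Let $t$ be the last step of a chain, so that $j_t=p$. In this appendix $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(P)$, and constants may depend on $\psi$.

\paragraph{Step 1: reduction to a mean.}
By Proposition \ref{PropLocal}, $\PP_t\phi\to P\phi$ in probability for every bounded $\phi$. The functions $\psi$, $\partial_\theta\psi$, and $\psi\psi^\top$ are uniformly Lipschitz in $\theta$, so their averages converge uniformly on $\Theta$. The usual argument for estimating equations shows that $\hat\theta^{(l)}$ is consistent, that it solves the equation with probability tending to one, and that
\[
\hat\theta^{(l)}-\theta_0=\{I+o_P(1)\}\PP_t\varphi,\qquad nU^{(l)}\to\Sigma .
\]
It remains to find the joint limit of $\sqrt n\,\PP_t\varphi=\sqrt n\,\Delta_t\varphi$ over the chains. The calculations below are linear in $\varphi$ and apply equally when different chains use different linear combinations of its coordinates. So we write them for scalar $\varphi$.

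Take $\phi_0=\varphi$ in \eqref{master}. By \eqref{under} and $t\ge C_1\log n$,
\begin{equation}\label{lin}
\sqrt n\,\Delta_t\varphi=\sqrt n\,\Delta_0E_O\phi_t+\sqrt n\sum_{k=0}^{t-1}\xi_k+o_P(1).
\end{equation}

\paragraph{Step 2: the limiting iteration.}
Let $A_j^\circ$ be $A_j$ with $\Pi_j$ replaced by the identity, and let $\phi_k^\circ$ be the corresponding iterates of $\varphi$. As $h\to0$, the $\Pi_j$ are uniformly bounded and converge strongly to the identity in $L^2(dx)$. Hence $\|\phi_k-\phi_k^\circ\|\to0$ for each fixed $k$. By Proposition \ref{PropStab} with $q=2$,
\[
\|N\phi_k\|+\|\phi_{k+1}-\phi_k\|\le C\lambda^k ,
\]
and the same bound passes to $\phi_k^\circ$. So $\phi_k^\circ$ converges to an observed function $\phi_\infty$, and $\|E_O\phi_t-\phi_\infty\|\to0$.

We have
\[
A_j^\circ\phi-\phi=r_jD_jb_j\phi-(1-r_j)D_j\phi ,
\]
and this increment has two properties.
\begin{enumerate}
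\item[(a)] Its conditional mean given $X$ is zero. Indeed, each of the two terms has conditional mean $a_jD_jb_j\phi$.
\item[(b)] It is orthogonal to every $\chi$ that satisfies $E(\chi\mid X)=0$ and is free of $x_j$ on the patterns with $r_j=0$. Indeed, such a $\chi$ is orthogonal to all functions $(1-r_j)D_jv$ and to all functions of $x$, and $r_jD_jb_j\phi=D_jb_j\phi-(1-r_j)D_jb_j\phi$.
\end{enumerate}

By (a), $E(\phi_k^\circ\mid X)=\varphi$ for all $k$. So, by \eqref{eif}, $\chi=\phi_\infty-\varphi^*$ is an observed function with $E(\chi\mid X)=0$. By (b), it is orthogonal to every increment, which gives $\langle\chi,\phi_\infty\rangle=\langle\chi,\varphi\rangle=0$. Also $\langle\chi,\varphi^*\rangle=\langle\chi,\tau\rangle=0$, with $\tau$ as in \eqref{eif}. Hence $\phi_\infty=\varphi^*$. The function $E_O\phi_t-\varphi^*$ is nonrandom and observed, so Chebyshev's inequality shows that the first term in \eqref{lin} is $\sqrt n\,\Delta_0\varphi^*+o_P(1)$. This term is common to all chains and converges to $N(0,\Sigma^*)$.

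Next apply (b) with $\chi=\varphi^*-\phi_{k+1}^\circ$, where $\phi_{k+1}^\circ=A_j^\circ\phi_k^\circ$. This gives
\[
\|\varphi^*-\phi_k^\circ\|^2=\|\varphi^*-\phi_{k+1}^\circ\|^2+\|\phi_{k+1}^\circ-\phi_k^\circ\|^2 .
\]
Summing over $k$, and using $E(\varphi^*\mid X)=\varphi$,
\begin{equation}\label{pyth}
\sum_{k\ge0}\|\phi_{k+1}^\circ-\phi_k^\circ\|^2=\|\varphi^*-\varphi\|^2=\Sigma^*-\Sigma .
\end{equation}

\paragraph{Step 3: the simulation noise.}
Put $v=t-k$ and $j=j_v$. Given everything that precedes it, each of $\sqrt n\,W_v\Lambda_j\phi_k$ and $\sqrt n\,M_v\phi_k$ is a sum of independent centered terms. Their conditional variances are
\begin{equation}\label{vars}
\PP_{v-1}(\Lambda_j\phi_k)^2\qquad\text{and}\qquad \PP_{v-1}\{(1-r_j)\var_{g_v}\phi_k\},
\end{equation}
where $\var_{g_v}$ is the variance over $x_j$ under $g_v$.

Multiply the first sum by the indicator that all cells have $\PP_{v-1}$-mass at most $C/K$. Multiply the second by this indicator and by the indicator that $g_v\le C$. With probability tending to one, all these indicators equal one. The modified sums are martingale differences, with variances at most $C|N\phi_k|_2^2\le C\lambda^{2k}$. Hence their total over $k\ge k_0$ has variance at most $C\lambda^{2k_0}$, uniformly in $n$.

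For fixed $k$, the functions $\phi_k$ and $\Lambda_j\phi_k$ are bounded uniformly in $n$, by (F2). By Proposition \ref{PropLocal}, the two variances in \eqref{vars} differ by $o_P(1)$ from $\|\Lambda_j\phi_k\|^2$ and $\|(1-r_j)D_j\phi_k\|^2$, respectively. These numbers converge. The two functions have disjoint supports, so the numbers add up to $\|\phi_{k+1}-\phi_k\|^2$, which tends to $\|\phi_{k+1}^\circ-\phi_k^\circ\|^2$. Lyapunov's condition holds. Thus the conditional characteristic function of each sum converges in probability to that of a centered normal law with nonrandom variance.

Order the sums with $k<k_0$ by chain, and by time within each chain. Removing them one at a time from the joint characteristic function, starting with the last, shows that they are asymptotically independent of one another and of $\sqrt n\,\Delta_0\varphi^*$. Now let $k_0\to\infty$. By \eqref{pyth}, the noise of each chain converges to an independent $N(0,\Sigma^*-\Sigma)$ variable. This proves the joint limit.

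Finally, $\sqrt n(\hat\theta_m-\theta_0)$ converges to $Z_0+m^{-1}\sum_lZ_l$. The matrix $n\hat T_m$ converges to $\Sigma$ plus $1+1/m$ times the sample covariance matrix of $Z_1,\dots,Z_m$. The two limits are independent, and the second has mean $\Sigma+(1+1/m)(\Sigma^*-\Sigma)=\Sigma_m$. It tends to $\Sigma^*$ as $m\to\infty$, by the law of large numbers. \qed

\end{document}
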